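\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\newcommand{\D}{\mathbb D}
\newcommand{\av}[1]{\langle #1\rangle}

\title{The Koebe function maximizes Brennan's integral near the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the extremal problem behind Brennan's conjecture at its critical end. For every $p<2$ close enough to $2$, the rotations of the Koebe function are the only normalized univalent functions that maximize $\int_\D|f'|^{-p}\,dA$. For the exterior class $\Sigma$ we prove a sharp weighted inequality for all $-2<p<2$, which connects Gronwall's area theorem with Brennan's conjecture. The proofs use a version of the recent critical point method that is exact for the extremal map, together with a stability estimate.
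\end{abstract}
\maketitle

\section{Introduction}
Brennan's conjecture \cite{Br} asserts that every conformal map $f$ of the unit disk satisfies
\begin{equation}\label{brennan}
\int_\D|f'|^{-p}\,dA<\infty,\qquad -\tfrac23<p<2,
\end{equation}
where $dA=dx\,dy/\pi$. The difficult end is $p\to2$, where the Koebe function $k(z)=z/(1-z)^2$ gives
\begin{equation}\label{koebe}
\lim_{p\uparrow2}\,(2-p)\int_\D|k'|^{-p}\,dA=64.
\end{equation}
Partial ranges were obtained in \cite{Br,Be99,HS}, among other works, and Aleman and Kouroupis \cite{AK} proved \eqref{brennan} for the elements of a continuous semigroup. The conjecture was settled in 2026 by OpenAI \cite{OA1} through a count of critical points. Binder, Ivrii, Prause and Smirnov \cite{BIPS} shortened that argument and obtained the bound $t^2/4$, $|t|\le2$, for the integral means spectrum of bounded maps.

These results determine the range of exponents. They do not say which map makes the integral largest. Let $\mathcal S$ be the class of univalent functions in $\D$ with $f(0)=0$ and $f'(0)=1$, and put $d_f=\operatorname{dist}(0,\partial f(\D))$. Recall that $d_f\ge\frac14$, with equality only for the rotations of $k$.

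\begin{theorem}\label{main}
There is an absolute constant $p_0<2$ such that for all $p\in(p_0,2)$ and all $f\in\mathcal S$
\[
\int_\D|f'|^{-p}\,dA\le\frac1{4d_f}\int_\D|k'|^{-p}\,dA .
\]
In particular, the rotations of the Koebe function maximize Brennan's integral, and there are no other maximizers.
\end{theorem}

For the class $\Sigma$ of functions $g(z)=z+b_0+b_1/z+\cdots$ univalent in $|z|>1$, an explicit weight gives a sharp result for every exponent. The integral below is taken first over circles.

\begin{theorem}\label{area}
Let $-2<p<2$, $p\ne0$. Every $g\in\Sigma$ satisfies
\begin{equation}\label{areaineq}
\int_{|z|>1}\bigl(|g'(z)|^{-p}-1\bigr)\Bigl(1+\frac1{|z|^2}\Bigr)^p\Bigl(1-\frac p{|z|^2}+\frac1{|z|^4}\Bigr)dA(z)\le C_p,
\end{equation}
where $C_p=p^2\int_0^1(1-t)(1+t)^{p-1}dt$. Equality holds if and only if $g(z)=z+b_0+b_1/z$ with $|b_1|=1$.
\end{theorem}

At $p=-2$ the inequality becomes the area theorem $\sum n|b_n|^2\le1$. For $0<p<2$ it implies \eqref{brennan}.

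By the distortion theorem, the limit $\alpha_f(\zeta)=\lim_{r\uparrow1}(1-r)/|f'(r\zeta)|$ exists and is at most $8$ at each point $\zeta$ of the unit circle. Theorem~\ref{main} shows that the same constant bounds all of these limits together.

\begin{corollary}\label{tips}
Every $f\in\mathcal S$ satisfies $\sum_{|\zeta|=1}\alpha_f(\zeta)^2\le16/d_f\le64$.
\end{corollary}

This is a counterpart, normalized at an interior point, of the inequality for tips of slits by which Carleson and Makarov \cite{CM} reformulated Brennan's conjecture.

\subsection*{Motivation}
Baernstein \cite{Ba} proved that $k$ maximizes the integral means of $|f|$ in $\mathcal S$. For negative powers of the derivative, its extremality was known for close-to-convex functions \cite{Le} and for an initial range of Taylor coefficients \cite{Be98,RW}. We know of no earlier result that identifies the maximizer of \eqref{brennan} in $\mathcal S$ for any $p\in(0,2)$.

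In \cite{AK} semigroups are proposed as a route to general conformal maps. Theorem~\ref{main} shows that they contain the worst case. For $p\in(p_0,2)$ it gives $\int_\D|\phi'/\phi'(0)|^{-p}dA\le\int_\D|k'|^{-p}dA$ for every conformal self-map $\phi$ of $\D$. By Fatou's lemma this bound is approached along the semigroup $\phi_t=k^{-1}(e^{-t}k)$ as $t\to\infty$.

The counting argument of Lemma~\ref{count} is due to \cite{OA1}, and we follow its presentation in \cite{BIPS}. We apply it to a potential chosen so that nothing is lost for $z+1/z$, which gives Theorem~\ref{area}. Passing to the unweighted integral in $\mathcal S$ produces an error term. Since we want an exact inequality, this error must be bounded linearly by the deficits in the count and in the one-quarter theorem. That is the main work of the paper. Strict forms of the count, aimed at growth exponents and asymptotic variance, appear in \cite{OA2,He}. The idea of gaining strictness by perturbing the potential is announced in \cite{BIPS}.

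We do not compute $p_0$. We also leave open whether $k$ maximizes the unweighted integral for all $0<p<2$, and whether it maximizes the mean of $|f'|^{-2}$ on each circle.

\subsection*{Notation}
We write $A\lesssim B$ for the one-sided bound $A\le CB$, and $A\asymp B$ when this holds in both directions. Constants are absolute unless stated otherwise.

\section{Background Material}
\subsection{Conformal maps in logarithmic coordinates}
The classical facts used below can be found in \cite{Du,Po}. For $g\in\Sigma$ put $z=e^w$, where $w=s+i\theta$ lies in the cylinder $s>0$, $\theta\in\mathbb R/2\pi\mathbb Z$. From now on $g$ is regarded as a function of $w$. We write $\av F(s)$ for the mean of $F$ over $\theta$, and $\int F\,dm=\int_0^\infty\av F\,ds$. Set
\[
Y=\frac{dg}{dw},\qquad N=\frac{Y'}Y,\qquad \sigma=\frac{Y''}Y-1,
\]
\[
V=\frac{2\cosh s}{|Y|},\qquad j=1-2\coth(2s)\Re N+|N|^2 .
\]
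The model map is $g_0=2\cosh w$. It has $Y_0=2\sinh w$, $V_0=\cosh s/|\sinh w|$ and $\sigma=j=0$.

Koebe's distortion theorem gives
\begin{equation}\label{dist}
|N^{(n)}|\le C(n)\min(s,1)^{-n-1},\qquad n\ge0.
\end{equation}
We call $g$ \emph{smooth} if it is univalent in a neighborhood of $|z|\ge1$.

To $f\in\mathcal S$ we attach the odd function
\[
g(w)=f(x)^{-1/2}=e^w+b_1e^{-w}+b_3e^{-3w}+\cdots,\qquad x=e^{-2w}.
\]
The function $g_0$ corresponds to $x/(1+x)^2$. A rotation of $f$ translates $\theta$ and multiplies $g$ by a unimodular constant. Put
\[
u=\log|Y/Y_0|,\qquad v=\log|g/g_0|,\qquad R=d_f^{-1/2}\in[1,2],\qquad \eta=2-R .
\]
Let $M(s)=\max_\theta|g|$. This function is increasing and locally Lipschitz, and $M(0)=R$. For almost every $s$ we have $M'(s)=|Y|$ at the points where the maximum is attained. Define
\[
u^*=\log\frac{M'}{2\sinh s},\qquad v^*=\log\frac M{2\cosh s}.
\]

\begin{lemma}\label{classical}
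Let $g$ be attached to $f\in\mathcal S$.
\begin{enumerate}[(i)]
\item We have $2\sinh s\le|g|\le Re^s$ and $|Y/g|\le\coth s$. The function $\log g$ is univalent in the half-plane $s>0$.
\item On the axis $\theta=0$ we have $0\le-v\le u$, and $u-3v$ is nonincreasing.
\item We have $v^*\le0$, $\int_0^\infty u^*\sinh s\,ds\le\eta/2$ and $\int_0^\infty|v^*|\cosh s\,ds\le3\eta/2$.
\item We have $1-|b_1|\le2\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the growth theorem, the maximum principle and the distortion bound for $Y/g=xf'/f$. Univalence follows from that of $g$ on the cylinder and from $\log g(w+2\pi i)=\log g(w)+2\pi i$.

On the axis, with $r=e^{-2s}$,
\[
e^{-2v}=|f(r)|\frac{(1+r)^2}r,\qquad e^{u-3v}=|f'(r)|\frac{(1+r)^3}{1-r},\qquad e^{u+v}=\frac{|F'(1/r)|}{1-r^2},
\]
where $F(\zeta)=1/f(1/\zeta)\in\Sigma$. So (ii) follows from Koebe's theorems and L\"owner's inequality $|F'(\zeta)|\ge1-|\zeta|^{-2}$.

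Applying (ii) to rotations gives $0\le-v^*\le u^*$. Hence $M-2\cosh s$ increases from $-\eta$ to $0$. This gives $\int2u^*\sinh s\,ds\le\eta$ and $|v^*|\le\log(2/R)\le\eta$. Since $\cosh s=\sinh s+e^{-s}$, (iii) follows. Likewise $M^2-4\cosh^2s$ increases from $R^2-4$ to $2|b_1|-2$, which proves (iv).
\end{proof}

By (iv) and the area theorem, the set omitted by $g$ has Lebesgue measure at most $4\pi\eta$. The area theorem also gives
\begin{equation}\label{dir}
|b_1-b|^2+\sum_{n>1}n|b_n|^2\le2\bigl(1-\Re(\overline bb_1)\bigr),\qquad|b|=1 .
\end{equation}

We will move circular means onto the axis. For $0<p<2$ put $q=p/2$, and let
\[
d\beta_q(t)=\frac{\sin\pi q}\pi\,t^{q-1}(1-t)^{-q}\,dt,\qquad0<t<1 .
\]
This probability measure has mean $q$, and its moments are the Taylor coefficients of $(1-x)^{-q}$. Let $\rho=|x|=e^{-2s}$. It follows that $\av{(1-\overline x)^{-q}H}=\int H(\rho^2t)\,d\beta_q(t)$ for every $H$ holomorphic in $\D$. Since $V_0=(1+\rho)/|1-x|$, the choice $H=(1-x)^{-q}\log(Y/Y_0)$ gives
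\begin{equation}\label{sweep}
\av{V_0^pu}(s)=(1+\rho)^p\int_0^1\frac{u(y)}{(1-\rho^2t)^q}\,d\beta_q(t),\qquad y=2s+\tfrac12\log\tfrac1t .
\end{equation}

\subsection{The critical point inequality}
Let $g\in\Sigma$ be smooth. A real function $\psi\in C_c^\infty$ on the open cylinder is \emph{admissible} if $h=2e^\psi\sinh s$ satisfies $\partial_s\log h>0$ and $\Delta\log h<0$. With $2\partial=\partial_s-i\partial_\theta$, put
\[
G_\psi=g-\frac Y{2\partial\log h},\qquad V_\psi=\frac{|\nabla h|}{|Y|},
\]
and let $J_\psi$ be the Jacobian of $G_\psi$.

When $\psi=0$ we omit the subscript. Then $V$ is as before, $G=g-Y\tanh s$, and differentiation gives
\begin{equation}\label{jac}
J=|Y|^2j\tanh^2s,\qquad V^2J=4j\sinh^2s .
\end{equation}
In the coordinate $1/z$, the map $G_\psi$ is smooth on the closed unit disk. It equals $g$ on the boundary and $b_0$ at the center.

\begin{lemma}[cf.\ \cite{OA1,BIPS}]\label{count}
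For admissible $\psi$ and $\lambda\ge0$ we have $\int_{\{V_\psi>\lambda\}}J_\psi\,dm\le0$.
\end{lemma}
\begin{proof}
Let $\xi\ne b_0$ be a regular value of $G_\psi$ that is not on the boundary curve. Almost every $\xi$ qualifies. Consider $W=h/|g-\xi|$ in the coordinate $1/z$. It vanishes on the unit circle and has at most one pole. Away from the pole, and in particular at the center, $\log W$ is smooth with negative Laplacian. Moreover
\[
2\partial\log W=\frac{2\partial\log h}{g-\xi}\,(G_\psi-\xi).
\]
So the critical points of $W$ are the solutions of $G_\psi=\xi$. At such a point $W=V_\psi$, and the Hessian determinant of $\log W$ has the sign of $-J_\psi$. Thus $J_\psi<0$ at maxima and $J_\psi>0$ at saddles.

For a regular level $\lambda>0$, each component of $\{W>\lambda\}$ is a disk by the minimum principle. The index theorem gives
\[
\#\text{maxima}-\#\text{saddles}=1-\#\text{poles}\ge0
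\]
in each component. There are finitely many critical points, so above every level there are at least as many maxima as saddles. Integrate in $\xi$ and use the area formula.
\end{proof}

For $p>-2$ we define the \emph{deficits}
\begin{equation}\label{deficit}
\begin{gathered}
D(\lambda)=-\int_{\{V>\lambda\}}J\,dm,\\
\Delta_p=-\int V^{p+2}J\,dm=(p+2)\int_0^\infty\lambda^{p+1}D(\lambda)\,d\lambda .
\end{gathered}
\end{equation}
Both are nonnegative. By Stokes' theorem, $2\pi D(0)$ is the Lebesgue measure of the omitted set.

\section{Proofs of the main results}
We begin by showing that the deficit controls the two expressions $\sigma$ and $j$ that vanish for $g_0$.

\begin{lemma}\label{square}
Let $g\in\Sigma$ be smooth and $-2<p<2$. Then
\[
\int_{\{s<2\}}s^4|\sigma|^2V^p\,dm+\sup_{s\le2}s^2V^p\bigl(|s^2\sigma|^2+|s^2j|^{10}\bigr)\lesssim\Delta_p .
\]
The constant depends only on $p$, and it is absolute for $1\le p<2$.
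\end{lemma}
\begin{proof}
Cover $\{0<s\le2\}$ by disks $B_i$ with centers $w_i$ and radii $s_i/10$, where $s_i=\Re w_i\le2$, so that the disks $2B_i$ have bounded overlap. Let $\mathcal T_i$ be the set of real $\chi\in C_c^\infty(2B_i)$ with $s_i^n|\nabla^n\chi|\le1$ for $n=0,1,2$. Put
\[
a_i=\frac1{s_i^2V(w_i)^p}\sup_{\chi\in\mathcal T_i}\int\chi V^{p+2}J\,dm .
\]
By \eqref{dist} and \eqref{jac}, we have $a_i\lesssim1$ and
\begin{equation}\label{test}
\Bigl|\int\chi j\,dm\Bigr|\lesssim a_i,\qquad\chi\in\mathcal T_i .
\end{equation}
For finitely many $i$, choose $\chi_i\in\mathcal T_i$ attaining at least half of the supremum, and set $\psi=\sum a_i\chi_i$. There is an absolute $t_0>0$ such that $t\psi$ is admissible for $0\le t\le t_0$. By Lemma~\ref{count},
\[
\Phi(t):=\int V_{t\psi}^{p+2}J_{t\psi}\,dm\le0,\qquad\Phi(0)=-\Delta_p .
\]

Regard $G_{t\psi}=G_1+iG_2$ and $V_{t\psi}$ as functions of $(w,t)$. The point $w$ is critical for $h/|g-\xi|$ when $\xi=G_{t\psi}(w)$, and the critical value is $V_{t\psi}(w)$. Hence
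\[
d\log V_{t\psi}=\psi\,dt+\Re\frac{dG_{t\psi}}{g-G_{t\psi}} .
\]
The last term has zero exterior product with $dG_1\wedge dG_2$. Stokes' theorem for the form $V_{t\psi}^{p+2}\,dG_1\wedge dG_2$ therefore gives
\[
\Phi'(t)=(p+2)\int\psi\,V_{t\psi}^{p+2}J_{t\psi}\,dm .
\]
The definitions and \eqref{dist} show that, for small $t$,
\[
|V_{t\psi}^{p+2}J_{t\psi}-V^{p+2}J|\lesssim tV^p\bigl(|\psi|+s|\nabla\psi|+s^2|\nabla^2\psi|\bigr).
\]
By bounded overlap,
\[
0\ge\Phi(t)\ge-\Delta_p+(p+2)\bigl(\tfrac t2-Ct^2\bigr)\sum a_i^2s_i^2V(w_i)^p .
\]
Fix a small $t$ and exhaust the index set. We obtain $\sum_ia_i^2s_i^2V(w_i)^p\lesssim\Delta_p$.

It remains to show that $|s^2\sigma|+|s^2j|^5\lesssim a_i$ on $B_i$. Put $T=\coth2s$, so that $j=|N-T|^2-\sinh^{-2}2s$. Using $N'=\sigma+1-N^2$, we find
\[
\partial j+(N+T)j=(\overline N-T)\sigma .
\]
Multiplication by $N-T$ gives
\[
\sigma=\sinh^2(2s)\bigl[(N-T)\,\partial j+(N^2-T^2-\sigma)\,j\bigr].
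\]
Since $\sigma$ is holomorphic, its value at a point of $B_i$ is its average against a smooth radial bump of radius $s_i/20$. Insert the last formula and integrate by parts. Then \eqref{dist} and \eqref{test} give $|s^2\sigma|\lesssim a_i$.

Finally, $s^2j$ is bounded and its gradient is $O(1/s)$. Suppose $|s^2j|=\delta$ at a point of $B_i$. Then $j$ keeps its sign, and $|j|\gtrsim\delta/s_i^2$, on a disk of radius $\asymp\delta s_i$. A bump of height $\asymp\delta^2$ on this disk belongs to $\mathcal T_i$, so \eqref{test} gives $\delta^5\lesssim a_i$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{area}}]
The function $U=|Y|^{-p}$ satisfies
\[
p^2Uj=\Delta U+2p\coth(2s)\,\partial_sU+p^2U.
\]
Averaging in $\theta$ and writing $y=\av{V^p}$, we get
\begin{equation}\label{ode}
p^2\av{V^pj}\sinh^2s=\bigl(y'\sinh^2s+(p\tanh s-\sinh2s)\,y\bigr)'+(2\cosh2s-p)\,y .
\end{equation}
For the map $e^w$ we have $y=y_1:=(1+e^{-2s})^p$ and $j\sinh^2s=-e^{-2s}\tanh s$. Parseval's formula for $(dg/dz)^{-p/2}$ shows that $y-y_1\ge0$. It also shows that this difference and its derivative are $O(e^{-4s})$ at infinity. The left side of \eqref{areaineq} equals
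\[
L(g)=2\int_0^\infty(2\cosh2s-p)(y-y_1)\,ds .
\]

Let $g$ be smooth. Subtract from \eqref{ode} the same identity for $e^w$, and integrate. The boundary terms vanish, so
\begin{equation}\label{exact}
L(g)=C_p-\frac{p^2}2\Delta_p .
\end{equation}
They also vanish for $g_0$, because $sy\to0$ and $s^2y'\to0$ as $s\to0$ when $p<2$. Since $j=0$ for $g_0$, we get $L(g_0)=C_p$. The same holds for its rotations and translates.

For general $g$, apply \eqref{exact} to the dilates $g(rz)/r$ and let $r\downarrow1$. Fatou's lemma gives \eqref{areaineq}. If equality holds, the deficits of the dilates tend to zero. Lemma~\ref{square} then gives $j=0$ for $s<2$, and hence everywhere by real analyticity. But $j=4(|b_1|^2-1)e^{-4s}+O(e^{-5s})$ at infinity. So $|b_1|=1$, and the area theorem gives $b_n=0$ for $n>1$.
\end{proof}

We record two consequences. First, \eqref{exact} and $L(g_0)=C_p$ give, for smooth $g$,
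\begin{equation}\label{identity}
\int(2\cosh2s-p)(V^p-V_0^p)\,dm=-\frac{p^2}4\Delta_p .
\end{equation}
Second, for $f\in\mathcal S$ and $F(\zeta)=1/f(1/\zeta)$ we have $|f'(z)|^{-1}\le16|F'(1/z)|^{-1}$. So Theorem~\ref{area} bounds the integral in \eqref{brennan} uniformly on $\mathcal S$ for each $0<p<2$. Apply the case $p=1$ to $g$ composed with the Riemann map onto the half-disk of radius $10s_1$ about $i\theta_1$. For $w_1=s_1+i\theta_1$ with $s_1<1/10$, this gives
\begin{equation}\label{local}
\int_{\{|w-w_1|<5s_1,\ s>0\}}\frac{dm}{|Y|}\lesssim\frac{s_1^2}{|Y(w_1)|}.
\end{equation}

From now on $g$ is smooth and attached to $f\in\mathcal S$, and
\[
\tfrac74\le p<2,\qquad q=p/2,\qquad\varepsilon=2-p,\qquad\kappa=\eta+\Delta_p>0 .
\]
The next lemma supplies the main term. It is the only step where the size of a constant matters.

\begin{lemma}\label{bulk}
We have $\varepsilon\int(V^p-V_0^p)\,dm\le(1+9\varepsilon)\eta-\frac34\Delta_p$.
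\end{lemma}
\begin{proof}
Fix $s$ such that $M'(2s)$ exists. Rotate $f$ so that $|g|$ attains its maximum at height $2s$ on the axis. For $y\ge2s$, Lemma~\ref{classical}(ii) gives
\[
0\le u(y)\le u^*(2s)+3\bigl(v^*(y)-v^*(2s)\bigr).
\]
We have $V^p=V_0^pe^{-pu}\ge V_0^p(1-pu)$ and $(1+\rho)^p(1-\rho^2t)^{-q}\le\coth s$. Put $a=\frac12\log\frac1t$. Then \eqref{sweep} yields
\[
\av{V^p}-\av{V_0^p}\ge-2\coth s\,\Bigl[u^*(2s)+3\int\bigl(v^*(2s+a)-v^*(2s)\bigr)d\beta_q(t)\Bigr].
\]
Neither side depends on the rotation, so we may integrate in $s$. By Lemma~\ref{classical}(iii),
\begin{align*}
\int_0^\infty\bigl(v^*(y+a)-v^*(y)\bigr)\sinh y\,dy
&=\int_0^\infty|v^*(y)|\bigl(\sinh y-\sinh(y-a)_+\bigr)dy\\
&\le\tfrac32\eta\min(1,a)\le3\eta(1-t).
\end{align*}
Since $\int(1-t)\,d\beta_q=\varepsilon/2$, we obtain
\[
\int4\sinh^2s\,(V^p-V_0^p)\,dm\ge-(1+9\varepsilon)\eta.
\]
Now use \eqref{identity} and $2\cosh2s-p=\varepsilon+4\sinh^2s$.
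\end{proof}

In the next three lemmas we assume that $\kappa\le\kappa_0$, where $\kappa_0$ is a sufficiently small absolute constant. We compare $g$ with $g_0$ through $E=Y/Y_0$, which satisfies
\begin{equation}\label{wronski}
(E'\sinh^2w)'=\sigma E\sinh^2w .
\end{equation}
The first task is to choose the rotation.

\begin{lemma}\label{axis}
After a rotation of $f$, the following hold.
\begin{enumerate}[(i)]
\item On the axis, $u(s)\le1$ for $s\ge\kappa^2$.
\item $1-\Re b_1\lesssim\kappa$.
\item $|E-1|+s|E'|\lesssim\sqrt\kappa\,s^{-1/8}$ for $\kappa\le s\le2$ and $|\theta|\le s$.
\end{enumerate}
\end{lemma}
\begin{proof}
At any point with $\kappa^2\le s\le2$ and $V\gtrsim1/s$, Lemma~\ref{square} gives
\begin{equation}\label{pointwise}
s^2|\sigma|\lesssim\sqrt\kappa\,s^{-1/8},\qquad s^2|j|\lesssim\kappa^{1/20}.
\end{equation}
Let $\mu(s)=\min_\theta|Y|$. By the three circles theorem, $\log\mu$ is concave. At a minimum point, $N$ is real and is the slope of a supporting line of $\log\mu$. At such a point
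\[
j=(N-\coth s)(N-\tanh s).
\]

Put $b=b_1/|b_1|$. By \eqref{dir} and Lemma~\ref{classical}(iv), on the circle $s=1$ the functions $Y,Y'$ differ by $O(\sqrt\kappa)$ from those of $e^w+be^{-w}$. Therefore $\mu(1)/(2\sinh1)$ tends to $1$ as $\kappa\to0$. So does $N\tanh1$ at the minimum points of height $1$.

We claim that for all $s\in[\kappa^2,1]$ we have $\mu(s)\le3\sinh s$, and $N\ge0.9\coth s$ at the minimum points. Suppose this holds on $[s_1,1]$, and let $\max(0.9s_1,\kappa^2)\le s\le1$. Concavity gives $\mu(s)\lesssim s$ and $N\ge0.8\coth s$. Since $\tanh s\le0.6\coth s$, the factorization of $j$ and \eqref{pointwise} give
\[
|N-\coth s|\lesssim\kappa^{1/20}/s .
\]
So $\log(\mu(s)/(2\sinh s))$ differs from its value at $1$ by $O(\kappa^{1/20}\log\frac1\kappa)$. For small $\kappa_0$ both claimed bounds follow on the larger interval. Induction proves the claim, together with these two estimates.

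Rotate so that a minimum point of height $\kappa^2$ lies on the axis. Then $u(\kappa^2)\le\frac14$ and $|E'(\kappa^2)|\lesssim\kappa^{-2}$. For $s\ge\kappa^2$, Lemma~\ref{classical}(ii) gives
\[
u(s)\le(u-3v)(s)\le(u-3v)(\kappa^2)\le4u(\kappa^2)\le1.
\]
This proves (i).

By (i) and \eqref{dist}, we have $|E|\asymp1$ and $V\asymp1/s$ for $\kappa^2\le s\le2$, $|\theta|\le s$. Integrate \eqref{wronski} along the axis from $\kappa^2$, and then in the $\theta$ direction. Using \eqref{pointwise}, we get
\[
s^2|E'|\lesssim\kappa^2+\sqrt\kappa\,s^{7/8}.
\]
This gives the bound for $E'$ in (iii), and in particular $|E'(1)|\lesssim\sqrt\kappa$. For the map $e^w+be^{-w}$ the corresponding derivative has modulus $\asymp|1-b|$. Hence $|1-b|\lesssim\sqrt\kappa$. This gives (ii) and $|E(1)-1|\lesssim\sqrt\kappa$. Integrating $E'$ completes the proof of (iii).
\end{proof}

We keep this rotation and put $\gamma=g-g_0$. By \eqref{dir} with $b=1$,
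\begin{equation}\label{gamma}
\int|\gamma'|^2dm+\sup_s\av{|\gamma|^2}\lesssim\kappa,\qquad|u|+|v|\lesssim\sqrt\kappa\,e^{-2s}\quad(s\ge2).
\end{equation}
Because $g$ is odd, for $s<2$ it suffices to work in
\[
\Pi=\{0<s<2,\ |\theta|<\pi/2\},
\]
where $|\sinh w|\asymp|w|$.

We use a stopping time, in the spirit of \cite{BJ}. For $\kappa\le|\theta|<\pi/2$, let $\ell(\theta)$ be the largest $s\in(0,|\theta|)$ with $|E(s+i\theta)-1|=\frac12$, or $0$ if there is none. For $|\theta|<\kappa$ put $\ell(\theta)=\kappa$. Define
\[
\mathcal B=\{w\in\Pi:s<\ell(\theta)\},\qquad\mathcal G=\Pi\setminus\mathcal B .
\]
By Lemma~\ref{axis}(iii), $|E-1|\le\frac12$ on $\mathcal G$.

\begin{lemma}\label{stop}
We have
\[
\int_{\mathcal G}\frac{|E-1|^2}{|w|}\,dm+\int_{\mathcal B}\frac{1+|u|+e^{-u}}{|w|}\,dm\lesssim\kappa .
\]
\end{lemma}
\begin{proof}
Lemma~\ref{axis}(iii) handles the part of $\mathcal G$ where $s\ge|\theta|$. Fix $|\theta|\ge\kappa$. For $\ell<s\le|\theta|$ we have $|E|\asymp1$ and $V\asymp1/|\theta|$. Integrating \eqref{wronski} twice from $s=|\theta|$ gives
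\[
|E(s+i\theta)-1|\lesssim\sqrt\kappa\,|\theta|^{-1/8}+\int_s^{|\theta|}y\,|\sigma(y+i\theta)|\,dy .
\]
If $\ell>0$, extend the right side to $(0,\ell)$ by its value at $\ell$, which is $\gtrsim1$. Hardy's inequality yields
\[
\ell(\theta)+\int_\ell^{|\theta|}|E-1|^2ds\lesssim\kappa|\theta|^{3/4}+\int_\ell^{|\theta|}s^4|\sigma|^2ds .
\]
Divide by $|\theta|$ and integrate in $\theta$. Since $1/|\theta|\lesssim V^p$ in the last integral, Lemma~\ref{square} gives the required bound on $\mathcal G$, and also
\begin{equation}\label{ell}
\int_{\kappa<|\theta|<\pi/2}\frac{\ell(\theta)}{|\theta|}\,d\theta\lesssim\kappa .
\end{equation}
On $\mathcal B$ we have $|u|\lesssim1+\log(\ell/s)$ by \eqref{dist}. Using \eqref{ell}, and a direct computation for $|\theta|<\kappa$, we get $\int_{\mathcal B}(1+|u|)|w|^{-1}dm\lesssim\kappa$.

It remains to integrate $e^{-u}/|w|\asymp1/|Y|$ over $\mathcal B$. The part $|\theta|<\kappa$ contributes $O(\kappa)$, by \eqref{local} with $w_1=\kappa$. For the rest, what we have proved shows that
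\[
\int_{\Pi\cap\{|E-1|\ge1/4\}}\frac{dm}{|w|}\lesssim\kappa .
\]
By \eqref{dist}, each stopping point $\ell(\theta)+i\theta$ is the center of a disk of radius $\asymp\ell(\theta)$ on which $|E-1|\ge\frac14$. In particular all $\ell(\theta)$ are small.

The disks of radius $\ell(\theta)$ about the stopping points cover the rest of $\mathcal B$. By Vitali's lemma, there is a disjoint subfamily, with centers $\ell_i+i\theta_i$, whose fivefold enlargements still cover it. The last display gives $\sum\ell_i^2/|\theta_i|\lesssim\kappa$. Since $|Y|\asymp|\theta_i|$ at the centers, summing \eqref{local} finishes the proof.
\end{proof}

Lemma~\ref{stop} bounds quadratic quantities by $\kappa$. We also need a bound of order $\kappa$, and not just $\sqrt\kappa$, for a linear quantity. It comes from \eqref{identity} with exponent $1$.

\begin{lemma}\label{linear}
On the axis, $\int_0^\infty u(s)\,ds\lesssim\kappa$.
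\end{lemma}
\begin{proof}
We first show that $\Delta_1\lesssim\kappa$. Where $V\le\frac12$ we have $|Y|\ge2|Y_0|$, and so $|J|\lesssim|Y|^2\lesssim|\gamma'|^2$. For $\lambda\le\frac12$ it follows that
\[
D(\lambda)=D(0)+\int_{\{V\le\lambda\}}J\,dm\lesssim\kappa.
\]
In \eqref{deficit}, the levels $\lambda>\frac12$ contribute $O(\Delta_p)$ to $\Delta_1$. Thus $\Delta_1\lesssim\kappa$.

Now \eqref{identity} with exponent $1$ reads
\[
\int(2\cosh2s-1)V_0u\,dm=\tfrac14\Delta_1+\int(2\cosh2s-1)V_0(e^{-u}-1+u)\,dm .
\]
The right side is $O(\kappa)$ by Lemma~\ref{stop} and \eqref{gamma}. Since $u\ge0$ on the axis, \eqref{sweep} bounds the left side from below by
\[
\frac12\int_0^\infty u(y)\,\frac{\beta_{1/2}\bigl((e^{-2y},1)\bigr)}{(1-e^{-2y})^{1/2}}\,dy\ge\frac1\pi\int_0^\infty u(y)\,dy .\qedhere
\]
\end{proof}

We return to Brennan's integral. Since $|f'(x)|=e^{2s}|Y|/|g|^3$,
\[
\int_\D|f'|^{-p}dA=4^{p+1}I,\qquad I=\int\omega\,|g/2|^{3p}V^p\,dm,\qquad\omega=\frac{e^{-(4+2p)s}}{\cosh^ps}.
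\]
Let $I_0$ be the value of $I$ for $g_0$, and put
\[
P=\omega|\cosh w|^{3p},\qquad\tilde v=v+\log\frac2R,
\]
\[
K_0=1-P,\qquad K=1-\omega|g/R|^{3p}=1-Pe^{3p\tilde v}.
\]
Lemma~\ref{classical}(i) gives $K\ge0$. On $\Pi$ we have $0\le K_0\lesssim s+\theta^2$ and $V_0^p\lesssim|w|^{-2}$. Hence
\begin{equation}\label{K0}
K_0V_0^p\lesssim1/|w|\quad\text{on }\Pi,\qquad\av{K_0V_0^p}\lesssim1 .
\end{equation}
With this notation,
\begin{equation}\label{split}
(2/R)^{3p}I-I_0=\int(V^p-V_0^p)\,dm+Z,\qquad Z=\int(K_0V_0^p-KV^p)\,dm .
\end{equation}
The error $Z$ is invariant under rotations of $f$.

\begin{lemma}\label{error}
We have $Z\lesssim\kappa$, with no restriction on the size of $\kappa$.
\end{lemma}
\begin{proof}
For $s\ge2$ the integrand of $Z$ is $O(e^{-2s})$. So $K\ge0$ and \eqref{K0} give $Z\lesssim1$. We may therefore assume that $\kappa\le\kappa_0$ and use the rotation of Lemma~\ref{axis}. For the same reason, the strip $s<\kappa$ contributes at most $C\kappa$.

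For $s>\kappa$ write
\[
K_0V_0^p-KV^p=p\Lambda+\Xi,\qquad\Lambda=V_0^p(K_0u+3P\tilde v).
\]
We bound the integrals of $\Xi$ and $\Lambda$ from above.

\smallskip
\emph{Step 1: $\tilde v$ on the axis.} For $s\ge\kappa^2$, Lemmas~\ref{classical}(ii) and \ref{axis}(i) give
\[
\partial_sv\le(e^{u-v}-1)\tanh s\lesssim u\tanh s.
\]
Also $v\le0$, $v(\infty)=0$ and $\tilde v(\kappa^2)\le\kappa^2$, the last because $|g|\le Re^s$. Lemma~\ref{linear} now gives
\begin{equation}\label{vaxis}
|\tilde v(y)|\lesssim\kappa,\qquad\tilde v(y)\lesssim\kappa y,\qquad y\ge\kappa .
\end{equation}

\smallskip
\emph{Step 2: the remainder $\Xi$.} The inequalities $KV^p\ge KV_0^p(1-pu)$ and $KV^p\ge0$ give, respectively,
\begin{align}
\Xi&\le V_0^pP\bigl[e^{3p\tilde v}-1-3p\tilde v-pu(e^{3p\tilde v}-1)\bigr],\label{XiA}\\
\Xi&\lesssim V_0^p\bigl[K_0(1+|u|)+|\tilde v|\bigr].\label{XiB}
\end{align}
For $s\ge2$, \eqref{XiA} and \eqref{gamma} give $\Xi\lesssim\kappa e^{-4s}$.

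Let $Q=\{\kappa<s<\frac1{10},\ |\theta|<\frac1{10}\}$. On the rest of $\Pi\cap\{s>\kappa\}$ the function $V_0$ is bounded. There we put $a_0=|g_0|/2$ and $a_1=|g|/R$, so that $e^{\tilde v}=a_1/a_0$. Both numbers are bounded, $a_1\gtrsim s$, and $|a_1-a_0|\lesssim|\gamma|+\eta$. Treating separately the case $\frac12\le a_1/a_0\le2$ and its complement, we get from \eqref{XiA}
\[
\Xi\lesssim|a_1-a_0|^2\log(4/s)+|u|\,|a_1-a_0| .
\]
The integral of the right side is $O(\kappa)$, by \eqref{gamma} and Lemma~\ref{stop}.

Next let $w\in Q\cap\mathcal G$ and $r=\max(s,|\theta|)$. Put $B(\theta)=\int_\ell^{|\theta|}|E-1|\,ds$ if $|\theta|\ge\kappa$, and $B(\theta)=0$ otherwise. Since $\gamma'=Y_0(E-1)$, Lemma~\ref{axis}(iii) and \eqref{gamma} give $|\gamma(r)|\lesssim\sqrt\kappa$. Integrating from $r$ to $r+i\theta$ and then to $w$, we find
\[
|\gamma(w)-\gamma(r)|\lesssim|w|\bigl(\sqrt\kappa+B(\theta)\bigr),\qquad|\gamma(w)/g_0(w)|\le\tfrac12.
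\]
Together with \eqref{vaxis}, this yields
\begin{equation}\label{vgood}
|\tilde v(w)|\lesssim\kappa+|w|\bigl(\sqrt\kappa+B(\theta)\bigr)\lesssim|w| .
\end{equation}
So \eqref{XiA} gives
\[
\Xi\lesssim\frac{\tilde v^2+|\tilde v||E-1|}{|w|^2}\lesssim\frac{\kappa^2}{|w|^3}+\frac{\kappa+B(\theta)^2+|E-1|^2}{|w|}.
\]
Here $|w|>\kappa$, and $B(\theta)^2\le|\theta|\int_\ell^{|\theta|}|E-1|^2ds$ for $|\theta|\ge\kappa$. By Lemma~\ref{stop}, $\int_{Q\cap\mathcal G}\Xi\,dm\lesssim\kappa$.

On $Q\cap\mathcal B$ we use \eqref{XiB}. Its first term is handled by \eqref{K0} and Lemma~\ref{stop}. For the second, fix $|\theta|<\frac1{10}$ with $\ell=\ell(\theta)>\kappa$. At the stopping point, $|Y/g|\lesssim|\theta|$, and $|\tilde v|\lesssim|\theta|$ by \eqref{vgood}. Lemma~\ref{classical}(i) and the distortion theorem for $\log g$ give
\[
|Y/g|\lesssim\min\bigl(1/s,\ |\theta|\ell^3/s^3\bigr),\qquad s<\ell.
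\]
Therefore
\[
\int_0^\ell|\tilde v|\,ds\lesssim|\theta|\ell+\int_0^\ell s\,|\partial_sv|\,ds\lesssim|\theta|\ell+(|\theta|\ell^3)^{1/2}\lesssim|\theta|\ell .
\]
By \eqref{ell}, $\int_{Q\cap\mathcal B}V_0^p|\tilde v|\,dm\lesssim\kappa$. Altogether, $\int_{\{s>\kappa\}}\Xi\,dm\lesssim\kappa$.

\smallskip
\emph{Step 3: symmetrization.} For $H$ holomorphic in $x\in\D$, let $H^\sharp$ be obtained by replacing its Taylor coefficients with their real parts. Put $\mathbf u=(\log E)^\sharp$ and $\mathbf v=(\log(g/g_0))^\sharp$. These functions vanish at $x=0$ and agree with $u,v$ for $0<x<1$. The weights in $\Lambda$ are even in $\theta$, so $\av\Lambda$ is unchanged if we replace $u,v$ by $\mathbf u,\mathbf v$. We claim that
\begin{equation}\label{sym}
|\mathbf u(x)|+|\mathbf v(x)|\lesssim\kappa(1-|x|)^{-6}.
\end{equation}

We first show that $|\Re b_n|\lesssim n^3\kappa$ for $n>1$. Define $\chi$ on $[-2,2]$ by $\chi(2\cos\theta)=\cos n\theta$, and continue it to $\mathbb R$ along its tangent lines. Then $|\chi'|\lesssim n^2$ and $|\chi''|\lesssim n^4$. By Green's formula, $\oint_{s=0}\chi(\Re g)\,d\Im g$ is the integral of $\chi'(\Re\xi)$ over the omitted set. It is therefore $O(n^2\kappa)$. On $s=0$ we have $\Im g=\Im\gamma$, and
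\[
\oint_{s=0}\chi(\Re g_0)\,d\Im\gamma=-\pi n\Re b_n .
\]
To compare the two integrals, multiply $\chi(\Re g)-\chi(\Re g_0)$ by a cutoff equal to $1$ at $s=0$ and to $0$ for $s\ge1$. The gradient of the product is $O(n^4(|\gamma|+|\gamma'|))$. By Stokes' theorem and \eqref{gamma}, the two integrals differ by $O(n^4\kappa)$. This proves the coefficient bound.

Let $s\le2$, and let $H$ be either $E=1+\gamma'/Y_0$ or $g/g_0=1+\gamma/g_0$. Both $|Y_0|$ and $|g_0|$ are at least $2\sinh s$. The coefficient bound and Lemma~\ref{axis}(ii) give $|H^\sharp-1|\lesssim\kappa s^{-6}$. From \eqref{dir} we get $|H-1|\lesssim\sqrt\kappa\,s^{-2}$. Since $H'/H=O(1/s)$, we also have $|\log H|\lesssim1/s$. It follows that
\[
|\log H-(H-1)|\lesssim|H-1|^2/s\lesssim\kappa s^{-5}.
\]
This proves \eqref{sym} for $s\le2$, and the maximum principle gives the rest.

\smallskip
\emph{Step 4: the linear term $\Lambda$.} For $s\ge2$, \eqref{sym} and the Schwarz lemma give $|\av\Lambda|\lesssim\kappa e^{-2s}$. Let $\kappa<s<2$. On the circle $|x|=\rho$,
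\begin{gather*}
V_0^p=(1+\rho)^p(1-x)^{-q}(1-\rho^2/x)^{-q},\\
P=\frac{e^{(p-4)s}}{\cosh^ps}\Bigl(\frac{1+x}2\Bigr)^{3q}\Bigl(\frac{1+\rho^2/x}2\Bigr)^{3q}.
\end{gather*}
The right sides are holomorphic in $\D\setminus[-\rho^2,\rho^2]$. Write $\av\Lambda$ as a contour integral against $dx/(2\pi ix)$, using $\mathbf u$ and $\mathbf v$. Shrink the contour onto the circle $|x|=\rho^2/2$ and the two sides of the real segments $\rho^2/2\le\pm x\le\rho^2$.

The circle contributes $O(\kappa)$ by \eqref{sym}. On the negative segment only the terms containing $P$ have a jump. They are $O(\kappa(1-|x|)^{3p-6})$ there. Since $3p-6\ge-\frac34$, they also contribute $O(\kappa)$. As in \eqref{sweep}, the positive segment contributes
\[
(1+\rho)^p\int_{1/2}^1\frac{(1-P)\,u(y)+3P\,\tilde v(y)}{(1-\rho^2t)^q}\,d\beta_q(t),\qquad y=2s+\tfrac12\log\tfrac1t,
\]
where $P$ is the holomorphic expression above, evaluated at $x=\rho^2t$. On this segment $0<P\lesssim1$, $|1-P|\lesssim y$ and $(1-\rho^2t)^{-q}\lesssim1/y$. Using $u(y)\ge0$ and \eqref{vaxis}, we obtain
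\[
\av\Lambda(s)\lesssim\kappa+\int_{1/2}^1u\bigl(2s+\tfrac12\log\tfrac1t\bigr)\,d\beta_q(t).
\]
Integrate in $s$ and apply Lemma~\ref{linear}. This gives $\int_{\{s>\kappa\}}\Lambda\,dm\lesssim\kappa$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
Assume first that $g$ is smooth. By \eqref{split} and Lemmas~\ref{bulk} and \ref{error}, there is an absolute constant $C$ such that
\[
\varepsilon\bigl((2/R)^{3p}I-I_0\bigr)\le(1+C\varepsilon)\eta-\bigl(\tfrac34-C\varepsilon\bigr)\Delta_p .
\]
By \eqref{koebe}, $\varepsilon I_0\to1$ as $p\uparrow2$. Choose $p_0\in(\frac74,2)$ so that $C\varepsilon\le\frac34$ and $1+C\varepsilon\le\frac32\varepsilon I_0$ for $p_0<p<2$. Then
\[
(2/R)^{3p}\,I/I_0\le1+\tfrac32\eta\le(1-\eta/2)^{-3}=(2/R)^3 .
\]
Since $3p-3\ge2$, we conclude that $I\le(R/2)^2I_0=I_0/(4d_f)$.

For general $f\in\mathcal S$, apply this to $f_r(z)=f(rz)/r$. We have $d_{f_r}\ge d_f$ because $|f(z)|\ge d_f|z|$. Let $r\uparrow1$ and use Fatou's lemma. Uniqueness follows from the equality case of the one-quarter theorem.
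\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{tips}}]
Suppose that $\alpha=\alpha_f(\zeta)>0$. As $t\downarrow0$, the maps
\[
w\mapsto t^{-2}\bigl(f(\zeta(1-tw))-f(\zeta(1-t))\bigr)
\]
form a normal family on the right half-plane. Any limit $F$ is univalent and has $|F'(s)|=s/\alpha$ for $s>0$. Thus $\Re(sF''/F')=1$ on the axis. The distortion bound $|sF''/F'+1|\le2$ forces $F''/F'=1/w$, so $|F'(w)|=|w|/\alpha$. Consequently $|z-\zeta|/|f'(z)|\to\alpha$ nontangentially.

Integrating over sectors of opening close to $\pi$, we get for every $\delta>0$
\[
\liminf_{p\uparrow2}\,(2-p)\int_{\D\cap\{|z-\zeta|<\delta\}}|f'|^{-p}\,dA\ge\alpha^2 .
\]
Sum over any finite set of points $\zeta$, using disjoint neighborhoods. The result follows from Theorem~\ref{main} and \eqref{koebe}.
\end{proof}

\end{document}
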